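\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\XX}{\mathcal X}
\newcommand{\FF}{\mathcal F}
\newcommand{\bX}{\mathbf X}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Mixing and scaling exponents for the Hwa--Kardar equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hwa--Kardar model of a running sandpile. It is a viscous Burgers equation in~$\R^d$, $d=2,3$, with transport in one direction and a non-conservative random force that is white in time and smooth and homogeneous in space. We construct and classify its homogeneous stationary measures and prove convergence to them. We also show that the roughness and dynamic exponents are $\chi=\frac{1-d}{7-d}$ and $z=\frac6{7-d}$, as predicted in~1989. The proof combines $L^1$-contraction with a localised control that reproduces a Galilean boost.
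\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the large-time behaviour of the equation
\begin{equation}\label{eq}
\p_tu-\Delta u+u\,\p_1u=\rho*\xi,\qquad x=(x_1,y)\in\R\times\R^{d-1},\quad d\in\{2,3\}.
\end{equation}
Here $\xi$ is a space-time white noise, the convolution is in~$x$, and $\rho\in C_c^\infty(\R^d)$ is non-negative with integral~$1$. Arbitrary positive longitudinal and transversal viscosities, and an arbitrary strength of the noise, reduce to this case by scaling. The Cauchy problem is well posed in the space~$\XX$ of continuous functions growing more slowly than any power of~$|x|$ (see Lemma~\ref{l:cauchy}), and it defines a Markov process.

Hwa and Kardar~\cite{HK89,HK92} introduced~\eqref{eq} as a continuum model of self-organised criticality. Using a formal renormalisation group argument, they predicted a scale-invariant steady state. In that state, the fluctuations of~$u$ on a longitudinal scale~$\ell$ should have size~$\ell^\chi$ and relax in time~$\ell^z$, where
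\begin{equation}\label{exp}
\chi=\frac{1-d}{7-d},\qquad z=\frac6{7-d}\qquad\text{for }d<4.
\end{equation}
Even the existence of a steady state is a nonlinear effect when $d=2$: without the term $u\p_1u$, the variance of the solution grows like~$\log t$.

We prove these predictions for $d=2,3$. For each value of the mean there is a stationary solution which attracts other homogeneous solutions, and its exponents are given by~\eqref{exp}. The statements are in Section~\ref{s:result} and the proofs in Section~\ref{s:proof}.

On compact domains, the ergodic theory of forced conservation laws is well developed; see, for instance, \cite{DV15}. Our starting point is the paper of Shirikyan~\cite{Shi16}, which derives mixing for the Burgers equation on an interval from two facts: the flow does not increase $L^1$-distances, and the noise can imitate a suitable localised control. In the whole space, stationary solutions were constructed in~\cite{BCK14,BL19,DGR21,DDGLR23,Li26} for equations on the line, and in~\cite{Dun20} for the potential Burgers system in~$\R^2$ and~$\R^3$. In those works the force is the gradient of a homogeneous potential, which is not the case in~\eqref{eq}. See also~\cite{GL26} for mixing on the line. Sharp superdiffusive laws are known for models with conservative noise in dimension one~\cite{BQS11} and two~\cite{Yau04,CMT25}, and their proofs use an explicit invariant measure. No such measure is available here. We know of no earlier proof of the existence of a stationary measure for~\eqref{eq}, or of either formula in~\eqref{exp}.

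Several other ideas are borrowed. Tilting a random environment in a box, together with a symmetry of its law, is a standard route to superdiffusivity of polymers~\cite{Wut98,BTV08,Lac11}. Variance bounds for stochastic PDEs through the Malliavin derivative appear in~\cite{CKNP21}. The use of a corrector to turn a diffusion into a martingale comes from homogenisation~\cite{Koz85}. The ordering of homogeneous solutions by $L^1$-contraction goes back to Liggett~\cite{Lig76} and was developed for the Burgers equation in~\cite{DGR21}.

\subsection*{Notation}
We put $n=d-1$, so that $1/z=1-n/6$ and $\chi/z=-n/6$. We write $e_1$ for the first basis vector, $a^+=\max(a,0)$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The space~$\XX$ carries the norms $|u|_\gamma=\sup_x\langle x\rangle^{-\gamma}|u(x)|$, $\gamma>0$. The $L^p$-norm of a random variable is~$\|\cdot\|_p$. Initial data are always independent of~$\xi$. The $\sigma$-algebra~$\FF_s$ is generated by the initial datum and the noise up to time~$s$, and $\E_s=\E(\,\cdot\,|\FF_s)$. For a field~$u$ we set
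$$
U_\ell(t,x)=\frac1\ell\int_0^\ell u(t,x+re_1)\dd r,\qquad U=U_1,
$$
and define $\bar U_\ell,\hat U_\ell,\dots$ from $\bar u,\hat u,\dots$ in the same way.

A random field, or its law, is \emph{homogeneous} if the law is invariant under translations of~$\R^d$. If $u_0$ is homogeneous and $\E|u_0(0)|<\infty$, then for each~$y$ the \emph{line mean} $\lim_{\ell\to\infty}\ell^{-1}\int_0^\ell u_0(r,y)\dd r$ exists almost surely and in~$L^1$. It equals $\E u_0(0)$ when $u_0$ is ergodic under shifts in~$x_1$. The letters $C,c$ stand for positive constants that may change from line to line.

\section{Main result}
\subsection{The result}\label{s:result}

\begin{theorem}\label{t1}
For every $\theta\in\R$, equation~\eqref{eq} has an adapted $\XX$-valued solution $\bar u^\theta(t)$, $t\in\R$, which is stationary in space and time and has mean~$\theta$ and finite moments of all orders. If $u_0\in\XX$ is homogeneous, $\E|u_0(0)|<\infty$, and the line mean of~$u_0$ equals~$\theta$, then the solution with $u(0)=u_0$ satisfies
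\begin{equation}\label{conv}
\E\,|u(t,0)-\bar u^\theta(t,0)|\to0\quad\text{as }t\to\infty.
\end{equation}
Every homogeneous stationary measure with $\E|u(0)|<\infty$ is a mixture of the laws~$\mu_\theta$ of~$\bar u^\theta(0)$.
\end{theorem}

Let $(B,B')$ be a Brownian motion in $\R\times\R^n$, independent of everything else. We write~$\Q$ for the expectation over $(B,B')$ alone, while~$\E$ is the total expectation. The \emph{backward characteristic} with drift~$b$ issued from $(t,x)$ is the process $\bX_r=(X_r,Y_r)$ given by
\begin{equation}\label{char}
X_r=x_1-\int_0^rb(t-r',\bX_{r'})\dd r'+\sqrt2B_r,\qquad Y_r=y+\sqrt2B'_r.
\end{equation}
When $b$ is a solution of~\eqref{eq}, the law of~$\bX_r$ is the averaged response of that solution to a source placed $r$ units of time earlier; see~\eqref{mean}. By Galilean symmetry it is enough to describe $\bar u=\bar u^0$.

\begin{theorem}\label{t2}
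Let $\bX$ be the backward characteristic with drift~$\bar u$ issued from $(0,0)$, and let $\chi,z$ be given by~\eqref{exp}. Then, as $\ell,\tau\to\infty$,
\begin{gather}
\|\bar U_\ell(0,0)\|_2=\ell^{\chi+o(1)},\label{A}\\
\frac1\tau\int_0^\tau\E|X_r|\dd r=\tau^{1/z+o(1)},\qquad
\E\max_{r\le\tau}|X_r|=\tau^{1/z+o(1)},\label{B}\\
\|\E_0\bar U(\tau,0)\|_2=\tau^{\chi/z+o(1)}.\label{C}
\end{gather}
\end{theorem}

Thus perturbations spread over a longitudinal distance $\tau^{5/6+o(1)}$ for $d=2$ and $\tau^{2/3+o(1)}$ for $d=3$. Relation~\eqref{C} gives the exact rate of mixing in~$L^2(\mu_0)$ for the observable~$U$. We determine the exponents only, and make no claim about logarithmic corrections or limit laws.

\subsection{Scheme of the proof}
We study the martingale $M_s=\E_sU(t,0)$ and its integrand $G(s,x')$ with respect to~$\xi$.

\smallskip
{\it Step 1. Response.} The infinitesimal form of $L^1$-contraction says that $G\ge0$ and that $G(s,\cdot)$ has mass~$1$ on average. Galilean symmetry shows that this remains true conditionally on~$M_s$. Hence all moments of~$M$ are controlled by an upper bound for~$G$. Transversal diffusion gives $G\le C\tau^{-n/2}$ at time lag~$\tau$, which is not integrable in~$\tau$.

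\smallskip
{\it Step 2. Controllability.} A force that is constant in space translates the solution in the direction~$e_1$. A control localised in a box containing the characteristics has almost the same effect at $(t,0)$, and the noise can imitate it at bounded cost. The response must therefore be spread out in~$x_1$. If characteristics travel a distance~$L$ in time~$\tau$, the lags of order~$\tau$ contribute at most about $\tau^{-1/2-n/4}L^{1/2}$ to the variance. With $L\approx\tau$, this gives moment bounds that are uniform in time.

\smallskip
{\it Step 3. Propagation.} Conversely, small fluctuations give a small corrector and hence a better bound for~$L$. The two estimates improve each other until $L\approx\tau^{1/z}$. The first Wiener chaos provides matching lower bounds.

\smallskip
{\it Step 4. Stability and recurrence.} The mean $L^1$-distance between two homogeneous solutions never increases. It drops by a definite amount whenever their difference has substantial parts of both signs in a fixed box. By Step~2, this keeps happening until the distance is small.

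\section{Proof of the main result}\label{s:proof}
\subsection{Response}
The following lemma is proved in Section~\ref{s:cauchy}. It justifies all the expectations taken below.

\begin{lemma}\label{l:cauchy}
Let $u_0\in\XX$, and add to the right-hand side of~\eqref{eq} a deterministic force~$f$, bounded together with its $x$-derivatives. Almost surely there is a unique solution with $\sup_{t\le T}|u(t)|_\gamma<\infty$ for all $T,\gamma>0$. It is smooth in~$x$ for $t>0$ and non-decreasing in~$u_0$ and~$f$. It depends continuously on $(u_0,f)$ in the sense of locally uniform convergence. If $u_0$ is bounded by a constant, then the above suprema have finite moments, as do those of the $x$-derivatives over $[1/T,T]$.
\end{lemma}

Until Section~\ref{s:mix}, $u$ is the solution issued at $t=0$ from a homogeneous datum bounded by a constant.

\subsubsection*{Potentials}
The difference~$w$ of two solutions, possibly with different forces, satisfies
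\begin{equation}\label{lin}
\p_tw-\Delta w+\p_1(bw)=\p_1F,\qquad w(s)=\p_1\psi_0,
\end{equation}
where $b$ is their half-sum and $F,\psi_0$ have polynomial growth. Define its \emph{potential} by
\begin{equation}\label{pot}
\psi(t)=e^{(t-s)\Delta}\psi_0+\int_s^te^{(t-r)\Delta}(F-bw)\dd r.
\end{equation}
Then $\p_1\psi=w$, so that $\p_t\psi-\Delta\psi+b\p_1\psi=F$. By It\^o's formula,
\begin{equation}\label{rep}
\psi(t,x)=\Q\Bigl[\psi_0(\bX_{t-s})+\int_0^{t-s}F(t-r,\bX_r)\dd r\Bigr].
\end{equation}
All characteristics are driven by the same $(B,B')$, and we indicate the drift or the starting point by a superscript when necessary. Comparison for ordinary differential equations shows that $X_r$ is non-decreasing in~$x_1$ and non-increasing in~$b$. For the drift~$u$, put
$$
L_q(t,\tau)=\Bigl\|\max_{r\le\min(\tau,t)}|X_r-x_1|\Bigr\|_q.
$$
By homogeneity, this does not depend on~$x$.

\subsubsection*{Galilean symmetry}
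Let $m$ be a smooth deterministic function on $[s,\infty)$, and put $A(t)=\int_s^tm$. Let $\hat u$ solve~\eqref{eq} for $t\ge s$ with the additional force~$m'(t)$ and with $\hat u(s)=u(s)+m(s)$. Then
\begin{equation}\label{gal}
\hat u(t,x)=\check u(t,x-A(t)e_1)+m(t),
\end{equation}
where $\check u$ is obtained from~$u$ on replacing the noise after time~$s$ by $\xi(t,x+A(t)e_1)$. This is again a white noise, so $u$ and~$\check u$ have the same conditional law given~$\FF_s$. The characteristics of~$\hat u$ are those of~$\check u$ shifted by $A(t-r)e_1$. Hence, for any drift~$b$ lying between $u$ and~$\hat u$, and for $\tau\le t-s$,
\begin{equation}\label{sand}
\Bigl\|\max_{r\le\tau}|X^b_r-x_1|\Bigr\|_q\le2L_q(t,\tau)+\int_{t-\tau}^t|m|.
\end{equation}

\subsubsection*{The corrector}
Let $v$ be the solution with $v(s)=u(s)+\theta$, and let $\varphi$ be the potential of $v-u$ with $\psi_0=\theta x_1$ and $F=0$. Writing $\sigma=t-s$ and $b=(u+v)/2$, we have
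\begin{equation}\label{cor}
\varphi(t,x)=\theta\,\Q X^b_\sigma=\theta x_1+\Phi(t,x),\qquad
\Phi(t)=-\frac12\int_s^te^{(t-r)\Delta}(v^2-u^2)\dd r.
\end{equation}
We claim that
\begin{equation}\label{cormean}
\E_s\Phi(t,x)=-\frac{\theta^2\sigma}2-\int_{x_1-\theta\sigma}^{x_1}\E_su(t,r,y)\dd r.
\end{equation}
Indeed, $m_1=\E_su$ and $m_2=\frac12\E_su^2$ satisfy $(\p_t-\Delta)m_1=-\p_1m_2$. So the operator $\p_t-\Delta$ takes the right-hand side of~\eqref{cormean} to
$$
m_2(t,x)-(m_2+\theta m_1)(t,x-\theta\sigma e_1)-\theta^2/2.
$$
By~\eqref{gal} this equals $-\frac12\E_s(v^2-u^2)$. Both sides of~\eqref{cormean} vanish at $t=s$, and the claim follows. Dividing by~$\theta$ and letting $\theta\to0$, we get, for the drift~$u$,
\begin{equation}\label{straight}
\E_s\Q X_\sigma=x_1-\sigma\,\E_su(t,x).
\end{equation}

\subsubsection*{The Malliavin derivative}
We use the Clark--Ocone formula~\cite[Section~1.3]{Nua06}: if a random variable~$F$ and its Malliavin derivative $D_{s,x'}F$ are square-integrable, then the martingale $\E_sF$ has integrand $\E_sD_{s,x'}F$ with respect to~$\xi$. Fix~$t$ and put
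$$
M_s(x)=\E_sU(t,x),\qquad G(s,x';x)=\E_sD_{s,x'}U(t,x),
$$
omitting~$x$ when $x=0$. Let $\bar\rho(x)=\int_{-\infty}^{x_1}\rho(r,y)\dd r$. Since $Y$ is a Brownian motion, for any drift we have
\begin{equation}\label{K}
0\le\Q\,\bar\rho(\bX_\sigma-x')\le K(\sigma):=C(1+\sigma)^{-n/2}.
\end{equation}

\begin{lemma}\label{l:resp}
For $0\le s<t$ and $\sigma=t-s$,
\begin{gather}
D_{s,x'}U_\ell(t,x)=\ell^{-1}\Q\bigl[\bar\rho(\bX_\sigma^{x+\ell e_1}-x')-\bar\rho(\bX^x_\sigma-x')\bigr],\label{D}\\
0\le D_{s,x'}U_\ell\le K(\sigma)/\ell,\qquad \int_\R D_{s,x'}U(t,x)\dd x_1\le K(\sigma),\label{Dbound}\\
\E D_{s,x'}U_\ell(t,0)=\frac1\ell\int_0^\ell\E\rho(re_1+\bX^0_\sigma-x')\dd r.\label{mean}
\end{gather}
Moreover, for every even $p\ge2$,
\begin{equation}\label{mass}
\E\Bigl[M_s^{p-2}\int G(s,x')\dd x'\Bigr]=\E M_s^{p-2}.
\end{equation}
\end{lemma}

\begin{proof}
Replace $\xi$ by $\xi+\e h$ with $h\in C_c^\infty$. The difference quotient in~$\e$ solves~\eqref{lin} with $\psi_0=0$, $F=\bar\rho*h$, and a drift converging to~$u$. By~\eqref{rep}, $U_\ell$ is Lipschitz in~$\e$, and its derivative at $\e=0$ is the integral of~$h$ against the right-hand side of~\eqref{D}. That expression satisfies~\eqref{Dbound}, because $\Q\bar\rho(\bX^x_\sigma-x')$ is non-decreasing in~$x_1$ and obeys~\eqref{K}. Its integral in~$x'$ is $\ell^{-1}\Q(X_\sigma^{x+\ell e_1}-X^x_\sigma)$. It is therefore square-integrable, and so it is the Malliavin derivative; see~\cite[Chapter~5]{Bog98}. Formula~\eqref{mean} holds because $\bX^x$ and $x+\bX^0$ have the same law.

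Finally, \eqref{straight} gives
$$
\int G(s,x';x)\dd x'=\E_s\Q(X_\sigma^{x+e_1}-X_\sigma^x)=1-\sigma\,\p_1M_s(x).
$$
The field~$M_s$ is homogeneous, so $\E[M_s^{p-2}\p_1M_s]=0$. This proves~\eqref{mass}.
\end{proof}

\subsection{Controllability}

\begin{proposition}\label{p:block}
For every $\delta\in(0,1)$ there are an integer $k\ge1/\delta$ and a number~$C$ with the following property. If $p\ge2$ is even, $1\le\tau\le t$, and $L\ge\max(\tau^{1/z},L_{kp}(t,\tau))$, then
\begin{equation}\label{block}
\|M_{t-\tau}\|_p^2-\|M_{(t-2\tau)^+}\|_p^2\le Cp^5\,\tau^{-1/2-n/4}L^{1/2+\delta}.
\end{equation}
\end{proposition}

\begin{proof}
Put $s_1=(t-2\tau)^+$, $s_2=t-\tau$, $\lambda=L^{\delta/3}$, $k=\lceil24/\delta\rceil$, and $q=kp$. Note that $\lambda^k\ge L^8$.

\smallskip
{\it The control.} Let
$$
\Pi=[-\lambda L,\lambda L]\times[-\lambda\sqrt{q\tau},\lambda\sqrt{q\tau}\,]^n.
$$
Choose a box $\Pi'\supset\Pi$ with $|\Pi'|\le C|\Pi|$ such that $\rho*\mathbf 1_{\Pi'}=1$ on~$\Pi$. Set
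$$
a_0=\Bigl(\frac{\tau^3}{4|\Pi'|}\Bigr)^{1/2},\qquad
h_a=\frac{2a}{\tau^2}\mathbf 1_{[s_2,t]\times\Pi'}\quad\text{for }0\le a\le a_0.
$$
Then $\|h_a\|_{L^2}\le1$. Also $a_0^2\le\tau^{3-n/2}/L\le L^2$, since $3-n/2=3/z$.

Let $\tilde u$ be the solution driven by $\xi+h_a$. Let $\hat u$ be the solution with the additional force $2a/\tau^2$ on all of $[s_2,t]\times\R^d$. Then $u\le\tilde u\le\hat u$, and $\hat u$ has the form~\eqref{gal} with $A(t)=a$.

The difference $\hat u-\tilde u$ solves~\eqref{lin} from time~$s_2$, with $\psi_0=0$ and
$$
F(x)=\frac{2a}{\tau^2}\int_0^{x_1}(1-\rho*\mathbf 1_{\Pi'})(r,y)\dd r.
$$
This function vanishes on~$\Pi$, and $|F|\le2L|x_1|/\tau^2$. Consider the characteristic with drift $(\hat u+\tilde u)/2$ issued from $(t,0)$ or $(t,e_1)$. By~\eqref{sand}, it satisfies $\|\max_{r\le\tau}|X_r|\|_q\le4L$. We also have $\|\max_{r\le\tau}|Y_r|\|_q\le C\sqrt{q\tau}$. Hence it leaves~$\Pi$ before time~$\tau$ with probability at most $(C/\lambda)^q$. Formula~\eqref{rep} and the Cauchy--Schwarz inequality now give
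\begin{equation}\label{close}
\|\hat U(t,0)-\tilde U(t,0)\|_p\le CL^2\lambda^{-k/2}\le CL^{-2}.
\end{equation}

\smallskip
{\it Spreading of the response.} Let $s\in[s_1,s_2]$. By~\eqref{gal}, the martingale $\E_s\hat U(t,0)$ has integrand $G(s,x';-ae_1)$. By the Cameron--Martin theorem, the integrand of $\E_s\tilde U(t,0)$ is
$$
\tilde G_a(s,x')=\E_s[\mathcal E_aD_{s,x'}U(t,0)],\qquad
\mathcal E_a=\exp\bigl(\xi(h_a)-\tfrac12\|h_a\|_{L^2}^2\bigr).
$$
The density~$\mathcal E_a$ is independent of~$\FF_s$, and $\IP\{\mathcal E_a<1/\lambda\}\le C\lambda^{-k}$. Since $0\le D_{s,x'}U\le K(\tau)$, it follows that
$$
G(s,x')\le\lambda\tilde G_a(s,x')+CK(\tau)\lambda^{-k}.
$$
We average this inequality over $a\in[0,a_0]$ and use the second bound in~\eqref{Dbound}. This gives $G\le\kappa+\lambda J$, where
$$
\kappa=K(\tau)\Bigl(\frac\lambda{a_0}+C\lambda^{-k}\Bigr),\qquad
J(s,x')=\frac1{a_0}\int_0^{a_0}|\tilde G_a(s,x')-G(s,x';-ae_1)|\dd a.
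$$
Distinguishing the cases $G\le2\kappa$ and $G>2\kappa$, we obtain
\begin{equation}\label{G2}
G^2\le2\kappa G+4\lambda^2J^2.
\end{equation}
Apply the Burkholder--Davis--Gundy inequality to the martingales $\E_s(\tilde U-\hat U)(t,0)$. Together with~\eqref{close} and Minkowski's inequality, it yields
\begin{equation}\label{J}
\Bigl\|\int_{s_1}^{s_2}\!\!\int J^2\dd x'\dd s\Bigr\|_{p/2}\le Cp^2L^{-4}.
\end{equation}

\smallskip
{\it Conclusion.} Put $y_i=\|M_{s_i}\|_p$, so that $y_1\le y_2$. By It\^o's formula, \eqref{G2}, \eqref{mass}, \eqref{J}, and the inequalities of H\"older and Doob,
\begin{equation}\label{itoM}
y_2^p-y_1^p=\frac{p(p-1)}2\,\E\int_{s_1}^{s_2}M_s^{p-2}\!\int G^2\dd x'\dd s
\le Cp^4y_2^{p-2}(\kappa\tau+\lambda^2L^{-4}).
\end{equation}
The left-hand side is at least $y_2^{p-2}(y_2^2-y_1^2)$. The definition of~$a_0$ gives
$$
\tau K(\tau)\lambda/a_0\le Cp^{1/2}\lambda^{1+d/2}\,\tau^{-1/2-n/4}L^{1/2},
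$$
and $\lambda^{1+d/2}\le L^\delta$. The other terms in $\kappa\tau+\lambda^2L^{-4}$ are at most~$C/\tau$, because $L\ge\tau^{2/3}$. This proves~\eqref{block}.
\end{proof}

On the last unit of time, the computation~\eqref{itoM} with the bound $G\le K(0)$ gives
\begin{equation}\label{last}
\|M_t\|_p^2-\|M_{(t-1)^+}\|_p^2\le Cp^2.
\end{equation}

\subsection{Moments}

\begin{proposition}\label{p:mom}
We have $\sup_{t\ge0}\|u(t,0)\|_p<\infty$ for every~$p$. For all $q\ge1$ and $\zeta>1$, we have $L_q(t,\tau)\le C_{q,\zeta}\tau^\zeta$ for $t>0$ and $\tau\ge1$.
\end{proposition}

\begin{proof}
Fix $T\ge1$ and let $N_p=\max(1,\sup_{t\le T}\|u(t,0)\|_p)$. The constants below do not depend on~$T$. For even~$p$, It\^o's formula and homogeneity give
\begin{equation}\label{ito}
\frac{\mathrm d}{\mathrm dt}\E u^p=p(p-1)\,\E\bigl[u^{p-2}(c_0-|\nabla u|^2)\bigr],\qquad c_0=\frac12\int\rho^2.
\end{equation}
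Similarly, $\E u$ is constant in time. The function~$u$ takes the value $U(t,0)$ somewhere on the segment $[0,e_1]$. Integrating $\p_1|u|^{p/2}$ from that point, we find
\begin{equation}\label{poin}
\E\max_{[0,e_1]}u^p\le2\,\E U^p+\frac{p^2}2\,\E\bigl[u^{p-2}|\nabla u|^2\bigr].
\end{equation}
It follows from~\eqref{ito} and~\eqref{poin} that, for $t\le T$ and $\tau\ge1$,
\begin{equation}\label{supint}
\int_{(t-\tau)^+}^t\E\max_{[0,e_1]}u(r)^p\dd r\le Cp^2\tau N_p^p.
\end{equation}

We now estimate the characteristic issued from $(t,0)$. Let $\gamma\le\frac12$, let $q\ge1/\gamma$ be an integer, and put
$$
\Xi=\max_{r\le\min(\tau,t)}|X_r|,\qquad
I=\int_0^{\min(\tau,t)}\sup_{x_1}\frac{|u(t-r,x_1,Y_r)|}{(1+|x_1|)^\gamma}\dd r.
$$
The process~$Y$ is independent of~$u$. Summing~\eqref{supint} with $p=2q$ over unit segments, we get $\|I\|_{2q}\le C\tau N_{2q}$. By~\eqref{char}, $(1+\Xi)^{1-\gamma}\le1+I+\sqrt2\max_{r\le\tau}|B_r|$. Hence
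\begin{equation}\label{crude}
L_q(t,\tau)\le(Cq\tau N_{2q})^{1/(1-\gamma)}.
\end{equation}
So the second assertion follows from the first.

Take $\gamma=\delta=\frac1{20}$ and substitute~\eqref{crude} into~\eqref{block}. Since $n\ge1$ and $(\frac12+\delta)/(1-\gamma)<\frac35$, we obtain
\begin{equation}\label{block2}
\|M_{t-\tau}\|_p^2-\|M_{(t-2\tau)^+}\|_p^2\le Cp^6N_{2kp}\,\tau^{-3/20}.
\end{equation}

Suppose first that $u_0=0$, so that $M_0=0$. Summing~\eqref{block2} over dyadic~$\tau$ and adding~\eqref{last}, we get $\|U(t,0)\|_p^2\le Cp^6N_{2kp}$. At a time where $\E u^p$ attains its maximum over $[0,T]$, the derivative~\eqref{ito} is non-negative. There, \eqref{poin} gives $\E u^p\le2\E U^p+Cp^2\E u^{p-2}$. Consequently,
\begin{equation}\label{boot}
N_p\le Cp^3N_{2kp}^{1/2}\quad\text{for all even }p.
\end{equation}
By~\eqref{ito}, $N_p\le C\sqrt{pT}$, so $N=\sup_{p}p^{-6}N_p$, taken over even~$p$, is finite. Inequality~\eqref{boot} gives $N\le C(2k)^3N^{1/2}$, which bounds~$N$ independently of~$T$.

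If $|u_0|\le A_0$, then $u$ lies between the solutions issued from the constants~$\pm A_0$. Their moments are bounded by~\eqref{gal} and the case just treated.
\end{proof}

Let $\ell$ be an integer, so that $U_\ell$ is an average of translates of~$U$. By~\eqref{Dbound} and~\eqref{mean}, $\E\int(D_{s,x'}U_\ell)^2\dd x'\le K(t-s)/\ell$. Splitting the Clark--Ocone integral at time $(t-\tau)^+$, we get
\begin{equation}\label{var}
\|U_\ell(t,0)-\E_0U_\ell(t,0)\|_2^2\le\|M_{(t-\tau)^+}-M_0\|_2^2+\frac1\ell\int_0^\tau K(\sigma)\dd\sigma.
\end{equation}
By~\eqref{block2} with $p=2$, the first term on the right is at most $C\tau^{-3/20}$. Hence
\begin{equation}\label{var0}
\sup_{t\ge0}\|U_\ell(t,0)-\E_0U_\ell(t,0)\|_2\to0\quad\text{as }\ell\to\infty.
\end{equation}

\subsection{Propagation}
In this subsection $u_0=0$. We write $f\prec\tau^a$ if $\|f\|_q\le C_{q,\delta}\tau^{a+\delta}$ for all $q\ge1$, $\delta>0$ and $\tau\ge1$, uniformly in the other parameters. We call~$\zeta$ \emph{admissible} if $L_q(t,\tau)\le C_q\tau^\zeta$ for all $q,\tau\ge1$ and $t>0$. By Proposition~\ref{p:mom}, every $\zeta>1$ is admissible.

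\begin{proposition}\label{p:improve}
Let $\zeta\in(1/z,5/4]$ be admissible, and put $\beta=\frac14(3/z+\zeta)$. Then
\begin{equation}\label{past}
M_{(t-\tau)^+}\prec\tau^{\beta-1},
\end{equation}
and every number greater than $\zeta'=\beta+\frac12(1-\beta/\zeta)$ is admissible.
\end{proposition}

\begin{proof}
We have $\frac12<\beta<\min(\zeta,1)$ and $-\frac12-\frac n4+\frac\zeta2=2\beta-2$. Summing~\eqref{block} over the lags $\tau,2\tau,4\tau,\dots$ gives~\eqref{past}.

To prove the second assertion we may assume that $\tau\le t$. Let $s=t-\tau$ and $\theta=\pm\tau^{\beta-1}$, and define $v,b,\varphi,\Phi$ as in~\eqref{cor}.

\smallskip
{\it Size of the corrector.} We show that
\begin{equation}\label{Phi}
\theta^{-1}\Phi(t',x)\prec\tau^\beta\quad\text{for }t'\in[s,t],\ x\in\R^d.
\end{equation}
Put $\sigma=t'-s$. Split the integral in~\eqref{cormean} into unit intervals and a shorter remainder. By~\eqref{past} and Proposition~\ref{p:mom},
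$$
\|\E_s\Phi(t',x)\|_q\le\theta^2\tau+C|\theta|\sigma(1+\sigma)^{\beta-1+\delta}+C,
$$
so $\E_s\Phi\prec\tau^{2\beta-1}$.

If the noise is perturbed after time~$s$, then by~\eqref{pot} and~\eqref{cor} the increment of~$\Phi$ is the potential of the increment of~$v$ minus that of the increment of~$u$. As in Lemma~\ref{l:resp}, it follows that
$$
D_{r,x'}\Phi(t',x)=\Q\bigl[\bar\rho(\bX^v_{t'-r}-x')-\bar\rho(\bX^u_{t'-r}-x')\bigr],\qquad s<r<t'.
$$
This function of~$x'$ is bounded by $K(t'-r)$. Its $L^1$-norm is at most $\Q|X^v_{t'-r}-X^u_{t'-r}|$, which is $\prec\tau^\zeta$ by~\eqref{sand}. The Clark--Ocone formula and the Burkholder--Davis--Gundy inequality give
$$
\|\Phi-\E_s\Phi\|_q^2\le C\tau^\zeta\int_0^\tau K(r)\dd r\prec\tau^{\zeta+1-n/2}=\tau^{4\beta-2}.
$$
Thus $\Phi\prec\tau^{2\beta-1}$, which is~\eqref{Phi}.

\smallskip
{\it Increments of the characteristic.} Let $\bX$ have drift~$b$ and start from $(t,0)$. Put $N=\lceil\tau^{1-\beta/\zeta}\rceil$ and $r_j=j\tau/N$. We claim that
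\begin{equation}\label{incr}
\max_{r_j\le r\le r_{j+1}}|X_r-X_{r_j}|\prec\tau^\beta,\qquad
\theta^{-1}\Phi(t-r_j,\bX_{r_j})\prec\tau^\beta.
\end{equation}
First replace $X_{r_j}$ by a fixed integer~$i$, restarting the characteristic from $(i,Y_{r_j})$. The point $Y_{r_j}$ is independent of the noise and of the later Brownian increments. Both bounds then hold uniformly in~$i$: the first by~\eqref{sand}, since $r_{j+1}-r_j\le\tau^{\beta/\zeta}$, and the second by~\eqref{Phi}.

The characteristics and the function $\varphi/\theta$ are monotone in~$x_1$. So the modulus of each quantity in~\eqref{incr} is at most $1+|f_I|+|f_{I+1}|$, where $f_i$ is its value for the integer~$i$ and $I=\lfloor X_{r_j}\rfloor$. We have $I\prec\tau^2$ by~\eqref{sand}, and
$$
|f_I|\le(1+|I|)^{2/q}\Bigl(\sum_i(1+|i|)^{-2}|f_i|^q\Bigr)^{1/q}.
$$
Since $q$ is arbitrary, \eqref{incr} follows.

\smallskip
{\it The martingale.} For a fixed realisation of the noise, the sequence
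$$
\theta^{-1}\varphi(t-r_j,\bX_{r_j})=X_{r_j}+\theta^{-1}\Phi(t-r_j,\bX_{r_j}),\qquad0\le j\le N,
$$
is a martingale by~\eqref{rep}. Its increments are $\prec\tau^\beta$. Burkholder's inequality and~\eqref{incr} therefore give $\max_{r\le\tau}|X_r|\prec\tau^{\zeta'}$, because $N^{1/2}\tau^\beta\le2\tau^{\zeta'}$.

Finally, $b\ge u$ if $\theta>0$, and $b\le u$ if $\theta<0$. The characteristic with drift~$u$ lies between the two just estimated, so it obeys the same bound.
\end{proof}

The number $\zeta-\zeta'=(\zeta-\beta)(1-\frac1{2\zeta})$ is continuous in~$\zeta$ and positive for $\zeta>1/z$. Hence the infimum of the admissible exponents cannot exceed~$1/z$. Letting $\zeta\downarrow1/z$, we conclude that, for $t\ge\tau$ and the characteristic with drift~$u$ issued from $(t,0)$,
\begin{equation}\label{upper}
\max_{r\le\tau}|X_r|\prec\tau^{1/z},\qquad M_{t-\tau}\prec\tau^{-n/6}.
\end{equation}
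Take $\tau=\ell^z$ in~\eqref{var}. Since $1-n/2-1/z=-n/3=2\chi/z$, we get
\begin{equation}\label{upper2}
\|U_\ell(t,0)\|_2\le C_\delta\ell^{\chi+\delta}.
\end{equation}
This extends to all real $\ell\ge1$, because $\ell\mapsto\ell U_\ell$ is Lipschitz in~$L^2$.

We turn to lower bounds. Let $\ell,\sigma\ge1$. The right-hand side of~\eqref{mean} is a probability density in~$x'$. It gives mass at least~$\frac12$ to a box of volume $C(\ell+\E|X_\sigma|)\sigma^{n/2}$, so its squared $L^2$-norm is at least a constant divided by that volume. By the Clark--Ocone formula and Jensen's inequality, for $t\ge2\tau\ge2$,
\begin{equation}\label{lower}
\|\E_{t-\tau}U_\ell(t,0)\|_2^2\ge\int_\tau^{2\tau}\!\!\int(\E D_{t-\sigma,x'}U_\ell)^2\dd x'\dd\sigma
\ge\frac{c\,\tau^{1-n/2}}{\ell+\tau^{-1}\int_\tau^{2\tau}\E|X_\sigma|\dd\sigma}.
\end{equation}
Combine~\eqref{lower} for $\ell=1$ with each of the two bounds in~\eqref{upper}, and~\eqref{lower} for $\tau=\ell^z$ with the first of them. For every $\delta>0$, large $\tau$ and~$\ell$, and all sufficiently large~$t$, we obtain
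\begin{equation}\label{lower2}
\|M_{t-\tau}\|_2\ge\tau^{-n/6-\delta},\quad
\frac1\tau\int_\tau^{2\tau}\E|X_\sigma|\dd\sigma\ge\tau^{1/z-\delta},\quad
\|U_\ell(t,0)\|_2\ge\ell^{\chi-\delta}.
\end{equation}

\subsection{Stability and recurrence}\label{s:mix}
Let $u$ have a bounded homogeneous datum, and write Duhamel's formula starting from time $t-1$. Proposition~\ref{p:mom} and the smoothing properties of the heat kernel give, for every bounded set $\Pi\subset\R^d$ and every~$p$,
\begin{equation}\label{hold}
\sup_{t\ge1}\E\,\|u\|^p_{C^{1/4}([t,t+1]\times\Pi)}<\infty.
\end{equation}

\begin{lemma}\label{l:contr}
Let $u,u'$ be jointly homogeneous solutions driven by the same noise. Then $\alpha(t)=\E|u'(t,0)-u(t,0)|$ is non-increasing. Suppose, in addition, that for $t\ge t_0$ both solutions satisfy the bounds~\eqref{hold} and $\E|U'_\ell(t,0)-U_\ell(t,0)|\le\e$. Then $\alpha(t)\le3\e$ for $t\ge t_0+T_0$, where $T_0$ depends only on $\e$, $\ell$ and the constants in~\eqref{hold}.
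\end{lemma}

\begin{proof}
Let $w=u'-u$ and $b=(u+u')/2$. For $t'>t$, let $g(x',x)$ be the transition density, from time~$t$ to time~$t'$, of the diffusion with generator $\Delta+b\p_1$. This diffusion does not explode, so $\int g(x',x)\dd x=1$. We have $w(t')=w_+-w_-$, where
$$
w_\pm(x)=\int g(x',x)\,(\pm w(t,x'))^+\dd x'.
$$
By homogeneity, $\E w_\pm(0)=\E(\pm w(t,0))^+$. Therefore
$$
\alpha(t)=\alpha(t')+2\,\E\min(w_+(0),w_-(0)),
$$
which proves the first assertion.

Now take $t'=t+1$ and $\Pi=[0,\ell]\times[0,1]^n$. Let $\Omega_A$ be the event that $|b|\le A$ during $[t,t+1]$ on a fixed open ball containing~$\Pi$. The Dirichlet Green function of a uniformly parabolic operator with bounded coefficients has an interior lower bound depending only on the bounds for the coefficients and on the geometry~\cite{Aro68}. Thus, on~$\Omega_A$, we have $g(x',0)\ge c=c(A,\ell)$ for $x'\in\Pi$, and so
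$$
2\min(w_+(0),w_-(0))\ge c\,\Bigl(\int_\Pi|w(t)|-\Bigl|\int_\Pi w(t)\Bigr|\Bigr).
$$
By~\eqref{hold}, we can choose~$A$ so that $\|w(t,0)\|_2\,\IP(\Omega_A^c)^{1/2}\le\e$ for all $t\ge t_0$. Then $\alpha(t)-\alpha(t+1)\ge c\ell(\alpha(t)-2\e)$, and the second assertion follows.
\end{proof}

\subsubsection*{Construction of $\bar u^\theta$ and proof of Theorem~\ref{t2}}
Let $u^{(T)}$ be the solution that vanishes at time~$-T$. By~\eqref{var0} and Lemma~\ref{l:contr}, $u^{(T)}(t,x)$ is Cauchy in~$L^1$ as $T\to\infty$, locally uniformly in~$t$. By~\eqref{hold} and homogeneity, the convergence also holds in every~$L^p$ for the norms $\sup_{|t|\le R}|\cdot|_\gamma$. The limit~$\bar u$ is an adapted solution with mean zero and finite moments. It commutes with space-time shifts of the noise and is therefore stationary. By~\eqref{gal}, starting from the constant~$\theta$ gives~$\bar u^\theta$ in the same way.

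The characteristics of~$u^{(T)}$ converge in probability to those of~$\bar u$ on bounded time intervals. They converge in~$L^1$ as well, by~\eqref{upper}. The estimates \eqref{upper}, \eqref{upper2} and~\eqref{lower2} are uniform for large~$t$, so they pass to the limit. This proves~\eqref{A}--\eqref{C}.

\subsubsection*{Proof of~\eqref{conv}}
By~\eqref{gal}, we may assume that $\theta=0$. The solution~$u^0$ with zero datum satisfies~\eqref{conv} by construction, so it suffices to compare $u$ with~$u^0$.

Suppose first that $|u_0|\le A_0$. In view of~\eqref{var0} and Lemma~\ref{l:contr}, we only need to show that $m_1(t,0)\to0$ in~$L^1$, where $m_1=\E_0u$. By~\eqref{straight}, the function $x_1-tm_1(t,x)$ is non-decreasing in~$x_1$. Since $\E_0u^0=0$, for any $\e\in(0,1)$ we have
\begin{equation}\label{one}
m_1(t,0)\ge\E_0\bigl(U_{\e t}-U^0_{\e t}\bigr)(t,0)-\e.
\end{equation}
Let $\psi_0(x)=\int_0^{x_1}u_0(r,y)\dd r$. By~\eqref{rep},
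$$
\e t\,\bigl(U_{\e t}-U^0_{\e t}\bigr)(t,0)=\Q\bigl[\psi_0(\bX_t^{\e te_1})-\psi_0(\bX_t^0)\bigr].
$$
The drift here lies between the solutions issued from~$\pm A_0$. Hence \eqref{gal} and~\eqref{upper} give $\|X_t\|_2\le Ct$ for both characteristics. Furthermore, $|\psi_0|\le A_0|x_1|$. By the ergodic theorem and the independence of~$Y$ and~$u_0$,
$$
\E\sup_{|x_1|\le Rt}|\psi_0(x_1,Y_t)|=o(t)\quad\text{for every }R.
$$
So the first term on the right of~\eqref{one} tends to zero in~$L^1$. Since $\e$ is arbitrary and $\E m_1=0$, we conclude that $m_1(t,0)\to0$ in~$L^1$.

A general datum~$u_0$ can be approximated by bounded ones with zero line mean: truncate it, mollify, and subtract the line mean of the resulting Lipschitz field. The approximations converge to~$u_0$ in the norm $\E|\cdot(0)|$, since taking the line mean does not increase that norm. The first assertion of Lemma~\ref{l:contr} completes the proof of~\eqref{conv}.

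\subsubsection*{Stationary measures}
Let $\vartheta_t(y)$ be the line mean of a homogeneous solution with $\E|u_0(0)|<\infty$. Then $\vartheta_t=e^{t\Delta_y}\vartheta_0$. For bounded data, this follows by averaging Duhamel's formula over $x_1\in[0,\ell]$, since the contributions of the flux and the noise vanish as $\ell\to\infty$. The general case follows by approximation and Lemma~\ref{l:contr}.

Suppose that the law of~$u_0$ is stationary, and let $p_t$ be the heat kernel in~$\R^n$. Then
$$
\E|\vartheta_0(y)-\vartheta_0(0)|=\E|\vartheta_t(y)-\vartheta_t(0)|
\le\|p_t(\cdot-y)-p_t\|_{L^1}\,\E|u_0(0)|\to0.
$$
So the line mean is a single translation-invariant random variable~$\theta$. Conditionally on~$\theta$, the datum is homogeneous, and~\eqref{conv} applies. Hence the law of~$u_0$ is the corresponding mixture of the measures~$\mu_\theta$. Theorem~\ref{t1} is proved.

\subsection{Proof of Lemma~\ref{l:cauchy}}\label{s:cauchy}
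We use a time-dependent weight, in the spirit of~\cite{DGR21}. Let $Z$ solve $\p_tZ-\Delta Z=\rho*\xi+f$ with $Z(0)=0$. The function $v=u-Z$ must satisfy
$$
\p_tv-\Delta v+(v+Z)\p_1(v+Z)=0,\qquad v(0)=u_0.
$$
Fix $T>0$ and $\gamma\in(0,\frac12)$. Put $\omega=(R^2+|x|^2)^{1/2}$ and $V=\omega^{\gamma(1+t/T)}$. Choose $R$ so large that
\begin{equation}\label{R}
|u_0|\le\omega^\gamma,\qquad |Z|+|\p_1Z|\le\frac\gamma{4T}\log\omega\quad\text{on }[0,T]\times\R^d.
\end{equation}
The suprema of~$Z$ and its $x$-derivatives over unit cubes have uniform Gaussian tails. So such an~$R$ exists almost surely, and if $u_0$ is bounded by a constant, it can be chosen with finite moments of all orders.

We have $\p_tV=\frac\gamma TV\log\omega$, $|\nabla V|\le1$, and $|\Delta V|\le CV$. Together with~\eqref{R}, this shows that $V$ is a supersolution and $-V$ is a subsolution, provided that $R\ge R_0(\gamma,T)$. The solutions of the Dirichlet problems in large balls, with boundary value~$u_0$, therefore satisfy $|v|\le V$. Interior parabolic estimates~\cite{LSU68} allow us to pass to the limit, and they bound the $x$-derivatives polynomially in terms of local suprema. This gives existence, smoothness and the moment bounds.

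The difference~$w$ of two solutions satisfies a linear equation with a drift of sublinear growth. If the forces are ordered, Kato's inequality gives $\p_tw^+-\Delta w^++\p_1(bw^+)\le0$. Testing against $\langle x\rangle^{-N}$ with large~$N$ and applying Gronwall's lemma, we obtain monotonicity and uniqueness. Continuous dependence on data obeying a common bound~\eqref{R} follows from uniqueness and the interior estimates. \qed

\begin{thebibliography}{DDGLR23}
\bibitem[Aro68]{Aro68} D.~G. Aronson, Non-negative solutions of linear parabolic equations, \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968).
\bibitem[BCK14]{BCK14} Y. Bakhtin, E. Cator, K. Khanin, Space-time stationary solutions for the Burgers equation, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem[BL19]{BL19} Y. Bakhtin, L. Li, Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation, \emph{Comm. Pure Appl. Math.} 72 (2019).
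\bibitem[BQS11]{BQS11} M. Bal\'azs, J. Quastel, T. Sepp\"al\"ainen, Fluctuation exponent of the KPZ/stochastic Burgers equation, \emph{J. Amer. Math. Soc.} 24 (2011).
\bibitem[BTV08]{BTV08} S. Bezerra, S. Tindel, F. Viens, Superdiffusivity for a Brownian polymer in a continuous Gaussian environment, \emph{Ann. Probab.} 36 (2008).
\bibitem[Bog98]{Bog98} V.~I. Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.
\bibitem[CMT25]{CMT25} G. Cannizzaro, Q. Moulard, F. Toninelli, Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension, arXiv preprint (2025).
\bibitem[CKNP21]{CKNP21} L. Chen, D. Khoshnevisan, D. Nualart, F. Pu, Spatial ergodicity for SPDEs via Poincar\'e-type inequalities, \emph{Electron. J. Probab.} 26 (2021).
\bibitem[DV15]{DV15} A. Debussche, J. Vovelle, Invariant measure of scalar first-order conservation laws with stochastic forcing, \emph{Probab. Theory Related Fields} 163 (2015).
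\bibitem[DDGLR23]{DDGLR23} T.~D. Drivas, A. Dunlap, C. Graham, J. La, L. Ryzhik, Invariant measures for stochastic conservation laws on the line, \emph{Nonlinearity} 36 (2023).
\bibitem[Dun20]{Dun20} A. Dunlap, Existence of stationary stochastic Burgers evolutions on $\R^2$ and $\R^3$, \emph{Nonlinearity} 33 (2020).
\bibitem[DGR21]{DGR21} A. Dunlap, C. Graham, L. Ryzhik, Stationary solutions to the stochastic Burgers equation on the line, \emph{Comm. Math. Phys.} 382 (2021).
\bibitem[GL26]{GL26} P. Gao, L. Li, Polynomial mixing for stochastic viscous conservation law equation on the whole line, arXiv:2608.29824.
\bibitem[HK89]{HK89} T. Hwa, M. Kardar, Dissipative transport in open systems: an investigation of self-organized criticality, \emph{Phys. Rev. Lett.} 62 (1989).
\bibitem[HK92]{HK92} T. Hwa, M. Kardar, Avalanches, hydrodynamics, and discharge events in models of sandpiles, \emph{Phys. Rev. A} 45 (1992).
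\bibitem[Koz85]{Koz85} S.~M. Kozlov, The method of averaging and walks in inhomogeneous environments, \emph{Russian Math. Surveys} 40 (1985).
\bibitem[Lac11]{Lac11} H. Lacoin, Influence of spatial correlation for directed polymers, \emph{Ann. Probab.} 39 (2011).
\bibitem[LSU68]{LSU68} O.~A. Ladyzhenskaya, V.~A. Solonnikov, N.~N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.
\bibitem[Li26]{Li26} L. Li, Global solutions for continuous-time Burgers equations and infinite-volume polymer measures, arXiv:2611.08355.
\bibitem[Lig76]{Lig76} T.~M. Liggett, Coupling the simple exclusion process, \emph{Ann. Probab.} 4 (1976).
\bibitem[Nua06]{Nua06} D. Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.
\bibitem[Shi16]{Shi16} A. Shirikyan, Mixing for the Burgers equation driven by a localised two-dimensional stochastic forcing, arXiv preprint (2016).
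\bibitem[W\"ut98]{Wut98} M.~V. W\"uthrich, Superdiffusive behavior of two-dimensional Brownian motion in a Poissonian potential, \emph{Ann. Probab.} 26 (1998).
\bibitem[Yau04]{Yau04} H.-T. Yau, $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process, \emph{Ann. of Math.} 159 (2004).
\end{thebibliography}

\end{document}
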